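\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\gq}{\mathfrak{q}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\Flb}{\overline{\F}_\ell}
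\newcommand{\Qlb}{\overline{\Q}_\ell}
\newcommand{\rb}{\overline{\rho}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Cor}[Theorem]{Corollary}
\newtheorem{prop}[Theorem]{Proposition}
\newtheorem{lemma}[Theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Free products of decomposition groups]{Free products of decomposition groups in extensions with prescribed ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a totally real field $K$, a prime $\ell$, and a finite set of places $S$ containing the infinite places, the places above $\ell$, and at least one more. We show that decomposition groups in general position at the finite places of $S$ prime to $\ell$ generate, in the Galois group of the maximal extension of $K$ unramified outside $S$, the free profinite product of the absolute Galois groups of the completions. For $K=\Q$, the case of a single decomposition group is the theorem of Chenevier and Clozel. It follows that every finite group, with arbitrarily prescribed local behavior at such places, becomes a Galois group over some extension of $K$ without any new ramification. The proof uses automorphic forms on $\SO(2n+1)$ with prescribed inertial types.
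\end{abstract}

\maketitle

\section{Introduction and Main Theorem}

Fix a totally real field $K$, a prime $\ell$, and a finite set $S$ of places of $K$. We assume that $S$ contains the infinite places and the places above $\ell$, and that the set $S_0$ of its remaining members is not empty. Write $K_S$ for the maximal extension of $K$ unramified outside $S$ and $\Gamma_S$ for $\Gal(K_S/K)$. For each $v\in S$, a choice of embedding $K_S\to\overline{K}_v$ gives a homomorphism
$$\iota_v\colon \Gamma_v=\Gal(\overline{K}_v/K_v)\to\Gamma_S,$$
and changing the embedding conjugates $\iota_v$. We ask whether confining the ramification to $S$ forces any relation among these local Galois groups.

The question can be phrased as the injectivity of a single map. Suppose we are given:
\begin{enumerate}
\item A list of places $v_1,\dots,v_r$ of $S_0$, in which repetitions are allowed. If $\ell$ is odd, the list may include real places as well.
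\item An integer $s\geq 0$.
\end{enumerate}
Let $\widehat{F}_s$ be the free profinite group on $y_1,\dots,y_s$, and form the free product
$$\Pi=\Gamma_{v_1}\amalg\dots\amalg\Gamma_{v_r}\amalg\widehat{F}_s$$
in the category of profinite groups. A tuple $\bg=(g_1,\dots,g_{r+s})\in\Gamma_S^{r+s}$ determines a homomorphism $\iota_\bg\colon\Pi\to\Gamma_S$, which is $g_i\iota_{v_i}g_i^{-1}$ on the $i$th factor and which sends $y_j$ to $g_{r+j}$. Theorem~\ref{maintheorem} says that $\iota_\bg$ is injective for generic $\bg$.

When $\Gamma_S$ is replaced by the absolute Galois group of $K$, statements of this kind go back to Jarden~\cite{Jarden} and Geyer~\cite{Geyer}. Their proofs use Hilbert's irreducibility theorem, which gives no control over the ramified primes. For maximal pro-$p$ extensions, class field theory yields the free product decompositions known as Riemann's existence theorem for number fields, see~\cite{NSW}, Ch.~X. For $\Gamma_S$ itself, even the injectivity of one map $\iota_v$ is a deep fact. Chenevier~\cite{Chenevier} proved it for $K=\Q$ under a splitting hypothesis, by constructing automorphic forms with prescribed inertial behavior on unitary groups, and Chenevier and Clozel~\cite{CC} removed the hypothesis. Their theorem is the case $K=\Q$, $r=1$, $s=0$ of ours. Weinstein~\cite{Weinstein}, who cites Chenevier's application, showed that for Hilbert modular forms the weight and the inertial types at all places can be prescribed at once. We carry his method, in which the trace formula is combined with Mackey's formula for the character of a type, over to orthogonal groups of large rank. The additional difficulty is that we need the mod $\ell$ Galois representation to have large image. Khare, Larsen and Savin~\cite{KLS} obtain large image by ramifying at a specially chosen auxiliary prime, and we follow them in combining the theorems of Larsen--Pink and Hermite--Minkowski. But here no auxiliary prime is available, and we use instead a form of the Plancherel density theorem which survives reduction modulo $\ell$.

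Before stating the results we collect the facts we shall quote about odd orthogonal groups. We fix an isomorphism $\C\cong\Qlb$, and we identify characters of local Weil groups with characters of local fields by class field theory.

\subsection{Local Inertial Types.}\label{local}
Let $F$ be a finite extension of $\Q_p$, with $p\neq\ell$. By an \emph{inertial type} we mean an $n$-dimensional representation $\tau$ of the inertia group $I_F$ which has open kernel and extends to the Weil group $W_F$. We call $\tau$ \emph{$\ell$-irreducible} if it has an extension with finite image whose reduction modulo $\ell$ is irreducible.

Let $\pi$ be an irreducible smooth representation of $\GL(n,F)$ or of the split group $\SO(2n+1,F)$, and let $\phi$ be its Langlands parameter, which in the second case is defined in~\cite{Arthur}. We write $\sigma(\pi)$ for the semisimple representation $w\mapsto\phi(w,\diag(|w|^{1/2},|w|^{-1/2}))$ of $W_F$; its dimension is $n$ or $2n$. We shall use two facts.
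\begin{enumerate}
\item[(L1)] For each $\tau$ there is an irreducible smooth representation $\lambda_\tau$ of $\GL(n,\OO_F)$ such that every irreducible representation $\pi'$ of $\GL(n,F)$ containing $\lambda_\tau$ has $\sigma(\pi')\vert_{I_F}\cong\tau$. (Take any constituent of the representation induced from a type of~\cite{BK}.)
\item[(L2)] The map $\sigma$ is compatible with parabolic induction~\cite{Moussaoui}. In particular, if $\pi'$ is a constituent of the normalized Jacquet module of a representation $\pi$ of $\SO(2n+1,F)$ with respect to the Levi subgroup $\GL(n,F)$, then $\sigma(\pi)\cong\sigma(\pi')\oplus\sigma(\pi')^\vee$.
\end{enumerate}
We say that a representation $\pi$ of $\SO(2n+1,F)$ \emph{has type $\tau$} if $\sigma(\pi)\cong\sigma'\oplus\sigma'^\vee$ with $\sigma'\vert_{I_F}\cong\tau$.

\subsection{Global Inertial Types.}
From now on $n\geq 12$ is a multiple of $4$. Let $G/\OO_K$ be the special orthogonal group of the quadratic form $E_8^{n/4}\perp\langle t^2\rangle$. It is compact at the infinite places, and it is split and reductive over every $\OO_{K_v}$. Fix an irreducible representation $\xi$ of $G(K\otimes\R)$ with regular highest weight. A \emph{global inertial type} is a collection $\tau=(\tau_v)_{v\in S_0}$ of inertial types, and a \emph{twist} of $\tau$ is a collection $(\tau_v\otimes\chi_v)$, where $\chi_v$ is a character of $\OO_{K_v}^*$. Let $\cS(\tau)$ be the set of automorphic representations $\pi$ of $G(\A_K)$ which equal $\xi$ at infinity, have type $\tau_v$ at each $v\in S_0$, and are unramified at all other finite places.

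\begin{enumerate}
\item[(G)] To each $\pi\in\cS(\tau)$ is attached a representation $\rho_\pi\colon\Gamma_S\to\GSp(2n,\Qlb)$. Its multiplier is an odd power of the cyclotomic character, and for every finite $v\nmid\ell$ the semisimplification of $\rho_\pi\vert_{W_{K_v}}$ is $\sigma(\pi_v)\otimes|\cdot|^{(1-2n)/2}$.
\end{enumerate}
Indeed, by~\cite{Arthur} and~\cite{Taibi} the representation $\pi$ belongs to the packet of a global Arthur parameter. No two eigenvalues of the infinitesimal character of $\xi$ at a given place differ by $1$, so this parameter is a sum of regular algebraic cuspidal representations of symplectic type. These are tempered, and they have Galois representations with the stated properties, by~\cite{BLGGT}, Thm.~2.1.1, which incorporates the theorems of Caraiani and Bella\"iche--Chenevier. (The auxiliary results assumed in~\cite{Arthur} are supplied by~\cite{AGIKMS} and~\cite{HD}.)

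Let $\rb_\pi$ be the semisimplified reduction of $\rho_\pi$, acting on $V=\Flb^{2n}$. When $\rb_\pi$ is irreducible it preserves a nondegenerate alternating form up to the reduced multiplier, because the stable lattice is then unique up to homothety. Call a finite subgroup of $\GL(V)$ \emph{full} if there are a finite field $\F\subset\Flb$ and an $\F$-structure $V_0$ on $V$ such that the subgroup contains one of the following groups $E$ as a normal subgroup:
\begin{itemize}
\item $E=\Sp(V_0)$, for a nondegenerate alternating form on $V_0$;
\item (only if $\ell=2$) $E=$ the commutator subgroup of $\mathrm{O}(V_0)$, for a nondegenerate quadratic form on $V_0$.
\end{itemize}

\subsection{Main Theorem}

\begin{Theorem}\label{maintheorem}
The set of $\bg\in\Gamma_S^{r+s}$ for which
$$\iota_\bg\colon\Gamma_{v_1}\amalg\dots\amalg\Gamma_{v_r}\amalg\widehat{F}_s\longrightarrow\Gamma_S$$
is injective is a dense countable intersection of open sets.
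\end{Theorem}

For example, if $p$ and $\ell$ are any two distinct primes, the Galois group of the maximal extension of $\Q$ unramified outside $p\ell\infty$ contains the free product of any finite number of copies of $\Gal(\overline{\Q}_p/\Q_p)$, with each copy a decomposition group. In terms of fields, the theorem solves every Grunwald problem at the places $v_i$ after a base change inside $K_S$:

\begin{Cor}\label{maincor}
Let $H$ be a finite group, let $\phi_i\colon\Gamma_{v_i}\to H$ be arbitrary continuous homomorphisms for $1\leq i\leq r$, and let $K'/K$ be a finite extension. There are number fields $K\subset L\subset L'\subset K_S$, with $L'$ linearly disjoint from $K'$ over $K$, and an isomorphism $\Gal(L'/L)\cong H$, with the following property. There are distinct places $w_i\vert v_i$ of $L$ with $L_{w_i}=K_{v_i}$, such that the decomposition map at $w_i$ is conjugate to $\phi_i$.
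\end{Cor}

Moret-Bailly's theorem~\cite{MB} prescribes the behavior at \emph{all} the places above $v_i$, but gives no control over the ramification of $L/K$. In Corollary~\ref{maincor} the behavior is prescribed at as many places as one likes, though not at all of them, and no new prime ramifies. Section~\ref{Grunwald} contains a version of both results for arbitrary number fields. We prove nothing about the places above $\ell$; in particular we do not settle the case of a single ramified prime, which was left open in~\cite{CC}.

The automorphic input to the proof is the following existence theorem.

\begin{Theorem}\label{existence}
Let $\tau$ be a global inertial type with at least one $\ell$-irreducible component. Then there are a twist $\tau'$ of $\tau$ and a representation $\pi\in\cS(\tau')$ for which $\rb_\pi$ has full image.
\end{Theorem}

Sections~\ref{types} and~\ref{proofexistence} prove Theorem~\ref{existence}, and Section~\ref{proofmain} deduces Theorem~\ref{maintheorem}. Given a finite set $\Omega$ on which $\Pi$ acts, we choose the types so that each $\Gamma_{v_i}$ permutes the pieces of some orthogonal decomposition of $V$ just as it permutes $\Omega$. A full image is large enough to move all of these decompositions onto one another.

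\section{Types for $\SO(2n+1)$}\label{types}

\subsection{Definition of Types}
In this section $F$ is a $p$-adic field, with integers $\OO$, maximal ideal $\gp=(\varpi)$ and residue field $\F_q$. We fix an inertial type $\tau$ and put $\lambda=\lambda_\tau$. Our aim is to write down a representation of $G(\OO)$ which detects a highly ramified twist of $\tau$. No restriction on $p$ is needed.

Over $\OO$ we may take $G$ to be the special orthogonal group of the form ${}^txy+t^2$ on vectors $(x,t,y)\in\OO^n\oplus\OO\oplus\OO^n$. For $g\in G(F)$ let $A(g)$ be the upper left $n\times n$ block of $g$. The Levi subgroup $M\cong\GL(n)$ consists of the matrices $\diag(A,1,{}^tA^{-1})$. The two unipotent radicals $N$ and $\overline{N}$ consist of the matrices
$$u=\begin{pmatrix}1&-2b&Y-b\,{}^tb\\0&1&{}^tb\\0&0&1\end{pmatrix},\qquad
\overline{u}=\begin{pmatrix}1&0&0\\{}^t\overline{b}&1&0\\\overline{Y}-\overline{b}\,{}^t\overline{b}&-2\overline{b}&1\end{pmatrix},$$
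where $b,\overline{b}$ are column vectors and $Y,\overline{Y}$ are alternating. They have dimension $d=n(n+1)/2$. Let $N_m$ and $\overline{N}_m$ be the subgroups on which these coordinates lie in $\gp^m$, and put
$$\langle u,\overline{u}\rangle=\sum_i b_i\overline{b}_i+\sum_{i<j}Y_{ij}\overline{Y}_{ij}.$$
Inversion changes the sign of the coordinates. Multiplying the two matrices, we find for $u\in N_m$ and $\overline{u}\in\overline{N}_m$ that
\begin{equation}\label{commutator}
A(u\overline{u})\equiv 1\pmod{\gp^{2m}},\qquad \det A(u\overline{u})\equiv 1-2\langle u,\overline{u}\rangle\pmod{\gp^{3m}}.
\end{equation}

We shall only consider integers $m\geq\ord(2)+6$ for which $\lambda$ factors through $\GL(n,\OO/\gp^m)$. Let $\XX_m$ be the set of characters of $\OO^*$ which are trivial on $1+2\gp^{2m}$ but not on $1+2\gp^{2m-1}$. Let
$$J_m=\overline{N}_mM(\OO)N_m$$
be the preimage of $M(\OO/\gp^m)$ in $G(\OO)$. For $\chi\in\XX_m$ and $g\in J_m$, set
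$$\eta_\chi(g)=\chi(\det A(g))\,\lambda(A(g)).$$
If $g=\overline{u}\mu u$ and $g'=\overline{u}'\mu'u'$ are the factorizations of two elements of $J_m$, then $A(gg')=A(g)A(u\overline{u}')A(g')$. So Eq.~\eqref{commutator} shows that $\eta_\chi$ is a representation. Define
$$\Lambda_{\tau,\chi}=\Ind_{J_m}^{G(\OO)}\eta_\chi.$$

\begin{prop}\label{typeprop}
An irreducible smooth representation $\pi$ of $G(F)$ which satisfies $\Hom_{G(\OO)}(\Lambda_{\tau,\chi},\pi)\neq 0$ has type $\tau\otimes\chi$.
\end{prop}

\begin{proof}
The argument is the usual one for split strata, {\em cf}.~\cite{MP}. Let $\mathcal{V}\neq0$ be the $\eta_\chi$-isotypic subspace of $\pi$. We show that $\mathcal{V}$ injects into the Jacquet module $\pi_N$. Some constituent of $\pi_N$ then contains $\lambda\otimes(\chi\circ\det)$, and (L1) and (L2) finish the proof.

For a compact group $U$, write $e_U$ for averaging over $U$. Let $a=\diag(\varpi^{-1},1,\varpi)$, which is central in $M$, and let $N'=aN_ma^{-1}$. Then $N_m\subset N'\subset N_{m-2}$. For $u\in N'$ and $\overline{u}\in\overline{N}_m$, the element $u^{-1}\overline{u}u$ is congruent to $1$ modulo $\gp^m$, and $A(u^{-1}\overline{u}u)=A(u^{-1}\overline{u})$. By Eq.~\eqref{commutator}, applied with $m-2$ in place of $m$,
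$$\overline{u}\cdot ux=\chi\bigl(1+2\langle u,\overline{u}\rangle\bigr)\,ux\qquad\text{for all }x\in\mathcal{V}.$$
This character of $\overline{N}_m$ is nontrivial unless $u\in N_m$, and it is always trivial on the subgroup $a\overline{N}_ma^{-1}$. The first property gives $e_{\overline{N}_m}e_{N'}x=[N':N_m]^{-1}x$, so that $\Phi=a^{-1}e_{N'}$ is injective on $\mathcal{V}$. The second shows that $\Phi x$ is fixed by $\overline{N}_m$. It is also fixed by $N_m$, and $\Phi$ commutes with $M(\OO)$; hence $\Phi\mathcal{V}\subset\mathcal{V}$. It follows that $\Phi^j=a^{-j}e_{a^jN_ma^{-j}}$ is injective on $\mathcal{V}$ for all $j$. The groups $a^jN_ma^{-j}$ exhaust $N(F)$, so no nonzero vector of $\mathcal{V}$ dies in $\pi_N$.
\end{proof}

\subsection{Traces of types}
For $\gamma\in G(\OO)$ and $\beta\in\OO^*$ put
$$\Theta_m(\gamma,\beta)=\sum_{\chi\in\XX_m}\chi(\beta)\tr\Lambda_{\tau,\chi}(\gamma).$$
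A bound for these traces, as in~\cite{Weinstein}, would suffice for an asymptotic count of automorphic forms, but it would say nothing modulo $\ell$. We need to remove the terms with $\gamma\neq 1$ exactly.

\begin{lemma}\label{tracelemma}
There are integers $b_0,\dots,b_h$ and a number $c\in\Q^*$, depending only on $F$ and $\lambda$, with the following property. For each pair $(\gamma,\beta)$, and all $m$ larger than a bound depending on that pair,
$$\sum_{i=0}^h b_i\Theta_{m+i}(\gamma,\beta)=\begin{cases}c\,q^{2(d+1)m},&(\gamma,\beta)=(1,1),\\0,&\text{otherwise.}\end{cases}$$
\end{lemma}

\begin{proof}
We have $\#\XX_m\cdot[G(\OO):J_m]=c_0q^{2(d+1)m}$ for a constant $c_0\in\Q^*$. Let $\theta_m$ be $\Theta_m$ divided by this number. The average of the characters in $\XX_m$ is
$$\varphi_m=\tfrac{q}{q-1}\mathbf{1}_{1+2\gp^{2m}}-\tfrac{1}{q-1}\mathbf{1}_{1+2\gp^{2m-1}}.$$
Writing $\gamma^x=x^{-1}\gamma x$, Mackey's formula reads
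\begin{equation}\label{mackey}
\theta_m(\gamma,\beta)=\int_{\{x\in G(\OO)\,:\,\gamma^x\in J_m\}}\tr\lambda(A(\gamma^x))\,\varphi_m(\beta\det A(\gamma^x))\,dx,
\end{equation}
where $G(\OO)$ has volume $1$.

Clearly $\theta_m(1,1)=\dim\lambda$. We claim that $\theta_m(\gamma,\beta)\to0$ in $\C$ for every other pair. If $\gamma=1$, this holds because $\varphi_m(\beta)=0$ for large $m$. If $\gamma\neq1$, the domain of integration decreases to $\{x:\gamma^x\in M\}$. This is a proper subvariety of $G$, since the conjugates of $\gamma$ generate the simple group $G(\overline{F})$. So it has measure zero, and as the integrand is bounded the claim follows.

Next we show that the sequences $\theta_m(\gamma,\beta)$ eventually satisfy a linear recurrence which does not depend on $(\gamma,\beta)$. Recall that a semialgebraic set is defined by a Boolean combination of conditions ``$f$ is an $e$th power'', with $f$ a polynomial. We use two theorems of Denef (\cite{Denef84}, \cite{Denef85}; see also~\cite{CGH}, \S3):
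\begin{itemize}
\item If $Z\subset F^a\times\OO^b$ is semialgebraic, then the volume of the fiber of $Z$, as a function on $F^a$, lies in the $\Q$-algebra generated by the functions $\alpha$ and $q^\alpha$, where $\alpha\colon F^a\to\Z$ runs over the definable functions.
\item For each definable $\alpha$ there is a finite partition of $F^a$ into semialgebraic sets, on each of which $\alpha$ has the form $\frac1e\ord(f/g)$ with $f,g$ polynomials.
\end{itemize}
Since $\tr\lambda$ is locally constant, Eq.~\eqref{mackey} expresses $\theta_m(\gamma,\beta)$ as a fixed linear combination of such volumes, evaluated at the parameter $(\gamma,\beta,z)$ with $z=\varpi^m$. Only finitely many functions $\alpha$, polynomials and exponents occur; let $e$ be a common multiple of the exponents and denominators. Now fix $(\gamma,\beta)$. As $z\to0$, each of the polynomials either vanishes identically or is a constant multiple of $z^j(1+O(z))$, with $j$ at most its degree. Hence for large $m$ the piece of the partition containing $(\gamma,\beta,\varpi^m)$ depends only on $m$ modulo $e$. On each residue class every $\alpha$ is then an affine function of $m$, whose slope lies in a finite set independent of $(\gamma,\beta)$. So there is a nonzero $P\in\Z[X]$, independent of $(\gamma,\beta)$, which annihilates the sequence $\theta_m(\gamma,\beta)$ for large $m$, where $X$ acts by the shift $m\mapsto m+e$.

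Write $P=(X-1)^jP_1$ with $P_1(1)\neq0$. On each residue class the sequence $P_1\theta$ is eventually a polynomial in $m$. It converges, so it is eventually equal to its limit. That limit is $P_1(1)\dim\lambda$ at $(1,1)$ and zero at every other pair. Rewriting this in terms of $\Theta_m$ and clearing denominators gives the lemma.
\end{proof}

\section{Proof of Theorem~\ref{existence}}\label{proofexistence}

\subsection{The trace formula}
Let $v_0\in S_0$ be a place at which $\tau$ is $\ell$-irreducible. The symbols $q$, $\XX_m$ and $\Theta_m$ will now refer to $F=K_{v_0}$ and $\tau_{v_0}$. At each other place $v\in S_0$ we fix once and for all a character $\chi_v$ of the kind considered in Section~\ref{types}. For $\chi\in\XX_m$ define a representation of $U_0=G(\widehat{\OO}_K)$ by
$$\Lambda_\chi=\Lambda_{\tau_{v_0},\chi}\otimes\bigotimes_{v\in S_0\setminus\{v_0\}}\Lambda_{\tau_v,\chi_v}.$$
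Let $\cS_m$ be the finite multiset of pairs $(\pi,\chi)$ in which $\chi\in\XX_m$ and $\pi$ is automorphic with $\pi_\infty=\xi$. The multiplicity of a pair is the automorphic multiplicity of $\pi$ times $\dim\Hom_{U_0}(\Lambda_\chi,\pi_f)$. By Prop.~\ref{typeprop}, every $\pi$ which occurs lies in $\cS(\tau')$ for the corresponding twist $\tau'$ of $\tau$.

Let $Q$ be a finite set of places outside $S$, and let $\beta\in\OO_{K_{v_0}}^*$ have infinite order. Let $\widehat{T}$ be the diagonal torus of $\Sp(2n)$, put $T=\widehat{T}^Q\times\mathbf{G}_m$, and let $X^*$ be the character group of $T$. The Weyl group $W$ of $\Sp(2n)^Q$ acts on $T$. To $(\pi,\chi)\in\cS_m$ we attach the point
$$x(\pi,\chi)=\bigl((s_\gq(\pi))_{\gq\in Q},\chi(\beta)\bigr)\in T(\Qlb)/W,$$
where $s_\gq(\pi)$ is the Satake parameter. By (G) its coordinates are $\ell$-adic units, so it has a reduction $\overline{x}(\pi,\chi)\in T(\Flb)/W$. For $f\in\Qlb[X^*]^W$ put
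$$\Tr_m(f)=\sum_{(\pi,\chi)\in\cS_m}f(x(\pi,\chi)).$$

Suppose that $f=f_0z^j$, where $z$ is the coordinate on $\mathbf{G}_m$ and $f_0$ is the Satake transform of a spherical function $\check{f}_0$ on $\prod_{\gq\in Q}G(K_\gq)$. Define $\mu(f)$ to be $\check{f}_0(1)$ if $j=0$ and zero otherwise, and extend $\mu$ by linearity. Let $t$ run over representatives for the finite set $G(K)\backslash G(\A_{K,f})/U_0$, and let $e_t$ be the order of $G(K)\cap tU_0t^{-1}$. The trace formula for a compact quotient gives
\begin{equation}\label{traceformula}
\Tr_m(f_0z^j)=\sum_t\frac{1}{e_t}\sum_{\gamma\in G(K)}\varphi(t^{-1}\gamma t)\,\Theta_m\bigl(t_{v_0}^{-1}\gamma^{-1}t_{v_0},\beta^j\bigr).
\end{equation}
Here $\Theta_m$ is extended by zero to $G(K_{v_0})$, and $\varphi$ is the test function away from $v_0$. It is the product of $\check{f}_0$, the complex conjugates of the characters of $\xi$ and of the $\Lambda_{\tau_v,\chi_v}$ (extended by zero), and the unit elements of the Hecke algebras at the remaining places.

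The pairs $(t,\gamma)$ which contribute to Eq.~\eqref{traceformula} lie in a finite set independent of $m$. Therefore Lemma~\ref{tracelemma} yields a constant $c_1\in\Q^*$ such that for every $f$,
\begin{equation}\label{exact}
\sum_{i=0}^hb_i\Tr_{m+i}(f)=c_1q^{2(d+1)m}\mu(f)\qquad\text{for all $m\geq m_0(f)$.}
\end{equation}
What matters is that $b_i$ and $c_1$ do not depend on $f$, and that $q$ is prime to $\ell$.

Eqs.~\eqref{mackey} and~\eqref{traceformula} also show that there is a finite extension $E_0/\Q_\ell$ containing $\Tr_m(f)$ for all $m$ and all $f\in\Z[X^*]^W$. One need only adjoin the conjugates of $K$, the square roots of the norms $\mathrm{N}\gq$, and the character values of $\lambda_{\tau_{v_0}}$ and of the $\Lambda_{\tau_v,\chi_v}$. By linear independence of characters, the multiset of points $x(\pi,\chi)$ coming from $\cS_m$ is stable under $\Gal(\Qlb/E_0)$.

\subsection{Satake parameters modulo $\ell$}

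\begin{prop}\label{density}
The points $\overline{x}(\pi,\chi)$, for $(\pi,\chi)\in\bigcup_m\cS_m$, are Zariski dense in $T_{\Flb}/W$.
\end{prop}

For $f\in\Qlb[X^*]$ write $f^{(k)}$ for the function $x\mapsto f(x^k)$. The proof rests on the following nondegeneracy property of the Plancherel functional $\mu$.

\begin{lemma}\label{plancherel}
Let $f\in\Z_\ell[X^*]^W$ be nonzero modulo $\ell$, and let $c_1\in\Q^*$. It is impossible that for all $j\geq1$ and all $g\in\Z_\ell[X^*]^W$ we have
\begin{equation}\label{vanishing}
c_1\,\mu\bigl((f^jg)^{(k)}\bigr)\equiv0\pmod{\ell^j}
\end{equation}
for all sufficiently large powers $k$ of $\ell$.
\end{lemma}

\begin{proof}
Let $\alpha$ run over the positive roots of $\Sp(2n)^Q$. If $\alpha$ belongs to the factor indexed by $\gq$, put $t_\alpha=\mathrm{N}\gq^{-1}\in\Z_\ell^*$. Macdonald's formula for the spherical Plancherel measure~\cite{Macdonald} says that for invariant $g$,
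$$\mu(g)=\CT\Bigl(g\prod_\alpha\frac{1-e^\alpha}{1-t_\alpha e^\alpha}\Bigr),$$
where the product is expanded in nonnegative powers of the $e^\alpha$ and $\CT$ is the constant term. (The usual symmetric density is the average of this product over $W$.) The product equals $R_k/\prod_\alpha(1-t_\alpha^ke^{k\alpha})$, where
$$R_k=\prod_\alpha(1-e^\alpha)\bigl(1+t_\alpha e^\alpha+\dots+t_\alpha^{k-1}e^{(k-1)\alpha}\bigr).$$
Let $P_k\in\Z_\ell[X^*]$ be the element whose coefficient at $e^\nu$ is the coefficient of $R_k$ at $e^{k\nu}$. Then
$$\mu(g^{(k)})=\CT\Bigl(gP_k\Big/\prod_\alpha(1-t_\alpha^ke^\alpha)\Bigr).$$
The support of $P_k$ lies in the finite set $X^*\cap\sum_\alpha[0,1]\alpha$. By compactness there is an infinite sequence of powers $k$ of $\ell$ along which $P_k\to P$ in $\Z_\ell[X^*]$ and $t_\alpha^k\to\omega_\alpha$ in $\Z_\ell^*$. Put $D_\pm=\prod_\alpha(1-\omega_\alpha e^{\pm\alpha})$, so that $D_+D_-$ is invariant, and put
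$$H=\sum_{w\in W}w(D_-P).$$

Assume Eq.~\eqref{vanishing}. Take $g=D_+D_-\sum_we^{-w\nu}$ and pass to the limit along our sequence. We find that $c_1$ times the coefficient of $e^\nu$ in $f^jH$ is divisible by $\ell^j$. This holds for all $\nu$. Since $f\not\equiv0\pmod{\ell}$, Gauss's lemma gives $c_1H\equiv0\pmod{\ell^j}$ for all $j$. Thus $H=0$.

On the other hand, choose a total ordering of the group $X^*$ and compare leading terms. For $w\in W$ let $I_w$ be the set of positive roots $\alpha$ for which $w\alpha$ is positive in this ordering. The leading term of $wR_k$ is $\prod_{\alpha\in I_w}(-t_\alpha^{k-1}e^{kw\alpha})$. So the leading terms of $wP$ and $wD_+$ are
$$\prod_{\alpha\in I_w}(-t_\alpha^{-1}\omega_\alpha e^{w\alpha})\qquad\text{and}\qquad\prod_{\alpha\in I_w}(-\omega_\alpha e^{w\alpha}).$$
Since $w(D_-P)\cdot wD_+=D_+D_-\cdot wP$, the leading term of $w(D_-P)$ is that of $D_+D_-$ multiplied by the positive integer $\prod_{\alpha\in I_w}t_\alpha^{-1}$. These terms cannot cancel in the sum over $w$. Hence $H\neq0$, a contradiction.
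\end{proof}

\begin{proof}[Proof of Prop.~\ref{density}]
Write $[y]$ for the Teichm\"uller lift of the reduction of an $\ell$-adic unit $y$. If $y$ runs over a finite multiset of units stable under $\Gal(\Qlb/E_0)$, then the power series $\prod_y(1-yX)/(1-[y]X)$ has coefficients in $\OO_{E_0}$ and is congruent to $1$ modulo the maximal ideal. The coefficients of its logarithm therefore lie in $\ell^{-C}\OO_{E_0}$, for an integer $C$ depending only on $E_0$. In other words $\sum_y(y^k-[y]^k)$ is divisible by $k\ell^{-C}$ for all $k$. Apply this to the values taken on the points $x=x(\pi,\chi)$ by the characters in a $W$-orbit in $X^*$. By linearity we get
\begin{equation}\label{teich}
\Tr_m(g^{(k)})\equiv\sum_{(\pi,\chi)\in\cS_m}g([x]^k)\pmod{k\ell^{-C}}
\end{equation}
for all $g\in\Z_\ell[X^*]^W$, all $k$ and all $m$.

Suppose that some nonzero element of $\Flb[X^*]^W$ vanishes at every $\overline{x}(\pi,\chi)$. Multiplying it by its Galois conjugates and lifting, we obtain an $f\in\Z_\ell[X^*]^W$, nonzero modulo $\ell$, whose reduction vanishes at all these points. Let $k$ be a power of $\ell$. Then $f([x]^k)$ lies in an unramified extension of $\Q_\ell$ and reduces to $f(\overline{x})^k=0$, so it is divisible by $\ell$. By Eq.~\eqref{teich}, for $k\geq\ell^{j+C}$ and any $g\in\Z_\ell[X^*]^W$ we have $\Tr_m((f^jg)^{(k)})\equiv0\pmod{\ell^j}$ for every $m$. Taking $m$ large in Eq.~\eqref{exact} gives Eq.~\eqref{vanishing}, contrary to Lemma~\ref{plancherel}.
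\end{proof}

\subsection{The residual image}
An irreducible subgroup of $\GL(V)$ is \emph{primitive} if it does not permute the summands of any nontrivial direct sum decomposition of $V$. By Clifford's theorem, $V$ is isotypic under every normal subgroup of a primitive group.

\begin{lemma}\label{subgroups}
There are an integer $J$ and a proper closed $W$-stable subset $Z=-Z$ of $\widehat{T}_{\Flb}$, depending only on $n$ and $\ell$, with the following property. Every finite primitive subgroup $\Gamma\subset\GSp(V)$ which is not full has a subgroup of index at most $J$, in which each element of multiplier $1$ has the same eigenvalues as a point of $Z$.
\end{lemma}

\begin{proof}
By Larsen and Pink (\cite{LP}, Thm.~0.2), $\Gamma$ has normal subgroups $\Gamma_3\subset\Gamma_2\subset\Gamma_1$ such that $\Gamma_3$ is an $\ell$-group, $\Gamma_2/\Gamma_3$ is abelian, $\Gamma_1/\Gamma_2$ is a product of simple groups of Lie type in characteristic $\ell$, and $[\Gamma:\Gamma_1]$ is bounded in terms of $n$. Irreducibility gives $\Gamma_3=1$, and primitivity shows that $\Gamma_2$ is scalar. So $\Gamma_1$ is the central product of $\Gamma_2$ with quasisimple groups. There are at most $\log_2(2n)$ of these, as $V$ is isotypic. With finitely many exceptions up to isomorphism, each is a quotient of the group of fixed points of a Steinberg endomorphism of a simply connected simple algebraic group (\cite{KL}, \S5.1). Let $E$ be the product of the nonexceptional factors. It is normal in $\Gamma$, and $\Gamma_2E$ has index at most some $J=J(n,\ell)$. As $E$ is perfect, the elements of $\Gamma_2E$ of multiplier $1$ lie in $\pm E$.

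The $E$-module $V$ is isotypic. By Steinberg's restriction and tensor product theorems (\cite{KL}, \S5.4), $E$ lies in the image of a product $\mathbf{H}=\prod\mathbf{H}_j$ of simple algebraic groups acting on $V=(\bigotimes V_j)^{\oplus a}$, where $V_j$ is a nontrivial irreducible $\mathbf{H}_j$-module of $\ell$-restricted highest weight. (Each Frobenius twist contributes its own factor $\mathbf{H}_j$.) There are only finitely many possible pairs $(\mathbf{H},V)$. For each of them, the points of $\widehat{T}$ which have the same eigenvalues as an element of $\mathbf{H}$ form a closed subset $Z_{\mathbf{H}}$. Let $Z$ be the union of the sets $\pm Z_{\mathbf{H}}$ over those pairs with $Z_{\mathbf{H}}\neq\widehat{T}$. It remains to see that $\Gamma$ is full when $Z_{\mathbf{H}}=\widehat{T}$.

In that case $\mathbf{H}$ has rank at least $n$, and it contains a semisimple element with eigenvalues $(y,y^{-1},1,\dots,1)$, where $y\neq\pm1$. Such a matrix is not a tensor product of two matrices of size at least $2$. Indeed, neither factor could be scalar, since $y$ is a simple eigenvalue, and then every eigenspace would have codimension at least $\sqrt{2n}>2$. So $a=1$ and $\mathbf{H}$ is simple. A simple group of rank at least $n\geq12$ has no nontrivial restricted irreducible module of dimension $2n$ apart from the natural module of a classical group or its dual (\cite{Lubeck}, Thm.~5.1). Thus $E$ is a finite linear, unitary, symplectic or orthogonal group acting on its natural module. Since $E$ preserves an alternating form, the first two cases do not occur, and the last occurs only for $\ell=2$.
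\end{proof}

We can now prove Theorem~\ref{existence}. Let $K_1\subset K_S$ be the compositum of $K(\mu_\ell)$ with all the subextensions of $K_S/K$ of degree at most $\max(J,2n)$. It is a finite Galois extension of $K$ by the Hermite--Minkowski theorem.

Suppose for a moment that $(\pi,\chi)\in\cS_m$ and that $\rb_\pi$ is reducible. A representation of $W_{K_{v_0}}$ which agrees on inertia with an irreducible representation is an unramified twist of it. Since $\tau_{v_0}$ is $\ell$-irreducible, $\rb_\pi\vert_{\Gamma_{v_0}}$ therefore has exactly two constituents. So $\rb_\pi$ has an $n$-dimensional summand whose determinant $\delta$ is the reduction of $\chi^n\det\tau_{v_0}$ on inertia at $v_0$. The conductor of $\delta$ away from $v_0$ is bounded independently of $m$ and $\pi$: at the places above $\ell$ any character with values in $\Flb^*$ is tame, and at the other places of $S_0$ the restriction of $\rb_\pi$ to wild inertia is fixed. Choose an ideal $\mathfrak{f}$ divisible by this bound, by $v_0$, and by the conductor of $\det\tau_{v_0}$.

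Now choose a place $\gq_0\notin S$ which splits completely in $K_1$ and in the narrow ray class field of conductor $\mathfrak{f}$. It has a totally positive generator $\beta\equiv1\pmod{\mathfrak{f}}$, and this is our choice of $\beta$. Let $Q$ consist of $\gq_0$ together with one place outside $S$ for each conjugacy class of $\Gal(K_1/K)$, having that class as its Frobenius. By Prop.~\ref{density} there is a pair $(\pi,\chi)$ whose point $\overline{x}(\pi,\chi)=((s_\gq),z)$ satisfies the following open conditions:
\begin{enumerate}
\item Neither $z^n$ nor $z^{-n}$ is a product of $n$ of the $2n$ eigenvalues of $s_{\gq_0}$.
\item $\tr s_\gq\neq0$ for all $\gq\in Q$.
\item $s_{\gq_0}\notin Z$.
\end{enumerate}
By (G), the eigenvalues of $\rb_\pi(\Frob_\gq)$ are those of $s_\gq$ multiplied by a common scalar. For $\gq=\gq_0$ this scalar is $\pm1$, because $\mathrm{N}\gq_0\equiv1\pmod{\ell}$.

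If $\rb_\pi$ were reducible, the reciprocity law applied to $\beta$ would give $\delta(\Frob_{\gq_0})=z^{\pm n}$. As $n$ is even, this contradicts (1). If $\rb_\pi$ were imprimitive, $\Gamma_S$ would permute a set of between $2$ and $2n$ summands transitively, and this action would factor through $\Gal(K_1/K)$. Some element of a transitive group has no fixed point, so some $\Frob_\gq$ would have trace zero, contradicting (2). Finally, $\rb_\pi(\Frob_{\gq_0})$ has multiplier $1$ and lies in every subgroup of the image of index at most $J$. By (3) and Lemma~\ref{subgroups} the image is full. \qed

\section{Proof of Theorem~\ref{maintheorem}}\label{proofmain}

For an open normal subgroup $\Pi'\subset\Pi$, let $O(\Pi')$ be the set of $\bg$ with $\ker\iota_\bg\subset\Pi'$. If $\bg\in O(\Pi')$, then by compactness $\iota_\bg^{-1}(U)\subset\Pi'$ for some open normal $U\subset\Gamma_S$, and this condition depends only on $\bg$ modulo $U$. So $O(\Pi')$ is open. The group $\Pi$ is topologically finitely generated, so there are only countably many $\Pi'$, and $\iota_\bg$ is injective exactly when $\bg$ lies in every $O(\Pi')$. By Baire's theorem it suffices to prove that each $O(\Pi')$ is dense.

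We fix $\Pi'$ and a place $v_0\in S_0$ for the rest of this section.

\subsection{A permutation representation of $\Pi$}
Theorem~\ref{existence} requires an irreducible type at one place. For this reason we need an action of $\Pi$ in which the factors belonging to $v_0$ are transitive.

\begin{lemma}\label{transitive}
There is a continuous action of $\Pi$ on a finite set $\Omega$, with kernel contained in $\Pi'$, in which every factor $\Gamma_{v_i}$ with $v_i=v_0$ acts transitively.
\end{lemma}

\begin{proof}
We may assume that there is such a factor. Let $F=K_{v_0}$, with residue characteristic $p$, and let $H=\Pi/\Pi'$. Let $L/F$ be the finite Galois extension cut out by all the maps $\Gamma_{v_i}\to H$ with $v_i=v_0$, and let $\Delta=\Gal(L/F)$. There is a homomorphism $\Pi\to\Delta$ which is the natural map on these factors and is trivial on the others. Intersecting $\Pi'$ with its kernel, we may assume that each of these factors maps to $H$ through an injection $\Delta\to H$. Put $c=\#H/\#\Delta$.

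Choose a prime $a\nmid p(p-1)\#H$ which splits completely in $\Q(\mu_c,p^{1/c})$. Then the order of $p$ modulo $a$ divides $(a-1)/c$. Let $F_a/F$ be the unramified extension of degree $a$, with group $C$. There are $c$ pairwise nonisomorphic nontrivial simple $\F_p[C]$-modules $B_1,\dots,B_c$. They have the same dimension, and we identify their underlying sets with a single set $B$. The field $L'=LF_a$ has group $\Delta\times C$ over $F$. Consider the module
$$D=\F_p[\Delta]\otimes(B_1\oplus\dots\oplus B_c).$$
We claim that $\Gamma_{v_0}\to\Delta\times C$ lifts to a surjection $\Gamma_{v_0}\to D\rtimes(\Delta\times C)$.

Let $\epsilon=1-\frac1a\sum_{g\in C}g$, and let $Y$ be the image of $\epsilon$ on the pro-$p$ completion of $L'^*$. The group $C$ acts trivially on the $p$-power roots of unity in $L'$, so $Y$ is torsion-free. For each subgroup $\Delta'\subset\Delta$ it also acts trivially on $\widehat{H}^i(\Delta',L'^*)\cong\widehat{H}^{i-2}(\Delta',\Z)$, so $Y$ is cohomologically trivial. Hence $Y$ is a projective $\Z_p[\Delta\times C]$-module. Such a module is determined by its character (\cite{Serre}, \S16.1), and so the logarithm and the normal basis theorem show that $Y$ is free of rank $[F:\Q_p]$ over $\epsilon\Z_p[\Delta\times C]$. In particular $D$ is a quotient of $Y$. Local class field theory now gives a quotient of $\Gamma_{v_0}$ which is an extension of $\Delta\times C$ by $D$. The extension splits, because $D^C=0$ and $a\neq p$ imply $H^2(\Delta\times C,D)=0$. This proves the claim.

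Thus $\Gamma_{v_0}$ acts transitively on $D=B^{\Delta\times\{1,\dots,c\}}$ by affine maps. Each of these maps permutes the coordinates by a translation of $\Delta$ and applies a bijection of $B$ in each coordinate. For each $i$ with $v_i=v_0$, the injection $\Delta\to H$ makes $H$ a free $\Delta$-set, which we may identify with $\Delta\times\{1,\dots,c\}$. In this way $\Gamma_{v_i}\to H$ lifts to a homomorphism into the wreath product $\Sym(B)\wr H$ whose image is transitive on $\Omega=B^H$. On the other factors of $\Pi$, use the inclusion $H\subset\Sym(B)\wr H$. We obtain a homomorphism $\Pi\to\Sym(B)\wr H$ lifting $\Pi\to H$. The wreath product acts faithfully on $\Omega$, and the lemma follows.
\end{proof}

\subsection{Induced types}
Let $v\in S_0$ have residue characteristic $p$, and let $L/K_v$ be a Galois extension whose group $\Delta$ has order at least $3$. Let $R\subset\Gamma_v$ be the intersection of the wild inertia group of $L$ with the closure of the commutator subgroup of $\Gamma_v$. It is a normal pro-$p$ subgroup of $\Gamma_v$, on which every character of $W_{K_v}$ is trivial. Given characters $\psi_1,\dots,\psi_c$ of $\Gal(\overline{K}_v/L)$, put $X=\Delta\times\{1,\dots,c\}$. For $x=(\delta,j)\in X$, let $\psi_x$ be the restriction to $R$ of the conjugate of $\psi_j$ by $\delta$.

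\begin{lemma}\label{induced}
For every $c$ there are characters $\psi_1,\dots,\psi_c$ of finite order such that the $\psi_x$, $x\in X$, have pairwise distinct kernels and all have the same order, which is greater than $2$.
\end{lemma}

\begin{proof}
The image of $R$ under the reciprocity map of $L$ is the group $U^1$ of principal units of norm $1$ down to $K_v$. The logarithm identifies $U^1\otimes\Q$ with the elements of $L$ of trace zero. Since $\#\Delta\geq3$, this space has dimension at least $2$, and no nontrivial element of $\Delta$ acts on it as a scalar. So there are $c$ surjective homomorphisms $U^1\to\Z_p$ whose $c\,\#\Delta$ conjugates are pairwise nonproportional. Compose them with a character of $\Z_p$ of large order, and extend the results to characters of $L^*$ of finite order.
\end{proof}

For such characters, the restriction to inertia of $\bigoplus_j\Ind_{L/K_v}\psi_j$ is an inertial type of dimension $c\,\#\Delta$, whose restriction to $R$ is $\bigoplus_{x\in X}\psi_x$. If $c=1$ it is $\ell$-irreducible, because the $\psi_x$ remain distinct modulo $\ell$ and are permuted transitively.

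\subsection{Frames}
We now show that $O(\Pi')$ is dense. Let $\bg\in\Gamma_S^{r+s}$ and let $U\subset\Gamma_S$ be an open normal subgroup. We must find $u_1,\dots,u_{r+s}\in U$ such that $(u_ig_i)$ lies in $O(\Pi')$.

Take $\Omega$ as in Lemma~\ref{transitive}. For each $v\in S_0$ choose a finite quotient $\Delta_v$ of $\Gamma_v$, of order at least $3$, through which all the factors with $v_i=v$ act on $\Omega$. By enlarging $\Delta_{v_0}$ we may assume that its order $n$ exceeds $\max(12,[\Gamma_S:U])$ and is divisible by $4\,\#\Omega\prod_{v\in S_0\setminus\{v_0\}}\#\Delta_v$. For $v\in S_0$, let $\tau_v$ be the $n$-dimensional type given by Lemma~\ref{induced} with $\Delta=\Delta_v$ and $c=n/\#\Delta_v$, and write $R_v$ and $X_v$ for the corresponding $R$ and $X$. For a real place $v$, put $\Delta_v=\Gamma_v$ and let $X_v$ be a free $\Delta_v$-set with $n$ elements.

The type $\tau_{v_0}$ is $\ell$-irreducible. Theorem~\ref{existence} therefore provides a representation $\rb\colon\Gamma_S\to\GSp(V)$ with full image. Twisting does not affect the restriction of a type to $R_v$, so
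\begin{equation}\label{restriction}
\rb\vert_{R_v}\cong\bigoplus_{x\in X_v}\bigl(\overline{\psi}_x\oplus\overline{\psi}_x^{-1}\bigr)\qquad\text{for all }v\in S_0.
\end{equation}
Let $\F$, $V_0$ and $E$ be as in the definition of a full group. We make three remarks.

First, $E\subset\rb(U)$. Indeed $E\cap\rb(U)$ is a normal subgroup of index less than $n$ in $E$, and $E$ is quasisimple with simple quotient of order greater than $n$.

Second, every element of $\rb(\Gamma_S)$ is a scalar multiple of a similitude of $V_0$. For it normalizes the $\F$-span of $E$, which is $\mathrm{End}_\F(V_0)$. By the Skolem--Noether theorem it lies in $\Flb^*\GL(V_0)$, and it preserves the line of $E$-invariant forms. So $\Gamma_S$ acts on the set of subspaces of $V_0$, and commutators act as isometries of $V_0$.

Third, call a \emph{frame} an orthogonal decomposition $V_0=\bigoplus_{\omega\in\Omega}V_\omega$ into subspaces of equal dimension, which in the quadratic case are required to be split. The group $\Gamma_S$ acts on the set of frames, and $E$ acts on it transitively. This is Witt's theorem. In the quadratic case one notes also that $E$ has index $2$ in $\mathrm{O}(V_0)$, and that each frame is fixed by an orthogonal transvection, which lies outside $E$.

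\begin{lemma}\label{frames}
Frames exist. Moreover, for each $i\leq r$ there is a frame $(V^i_\omega)$ such that $\iota_\bg(\gamma)V^i_\omega=V^i_{\gamma\omega}$ for all $\gamma$ in the $i$th factor of $\Pi$.
\end{lemma}

\begin{proof}
Let $v=v_i$, and let $\Gamma_v$ act on $V$ through $g_i\iota_vg_i^{-1}$. We first construct an orthogonal decomposition of $V_0$ into isometric planes $P_x$, $x\in X_v$, with $\gamma P_x=P_{\gamma x}$.

Suppose that $v$ is finite. By the second remark $R_v$ acts on $V_0$ by isometries. Let $P_x$ be the subspace of $V_0$ fixed by $\ker\psi_x$. By Eq.~\eqref{restriction} and Lemma~\ref{induced} it is a plane, on which $R_v$ has the characters $\overline{\psi}_x^{\pm1}$. The $2n$ characters in Eq.~\eqref{restriction} are distinct, so the planes are mutually orthogonal and span $V_0$. They are permuted as required. In the quadratic case the two eigenlines in $P_x\otimes\Flb$ are the isotropic lines, so $P_x$ is split exactly when $\overline{\psi}_x$ takes values in $\F$. This depends only on the order of $\psi_x$, so the planes are isometric.

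Suppose that $v$ is real, so that $\ell$ is odd and $E=\Sp(V_0)$. Complex conjugation acts as an involution of multiplier $-1$. It is therefore a scalar multiple of an element $g\in\GSp(V_0)$ with $g^2=b$ and multiplier $-b$, for some $b\in\F^*$. Over $\Flb$ such elements correspond to ordered pairs of complementary Lagrangians, so they form one $\Sp(V)$-orbit with connected stabilizer $\GL(n)$. By Lang's theorem, those defined over $\F$ form one orbit under $\Sp(V_0)$. One of them is the sum of $n/2$ copies of the map $(x,y)\mapsto(\kappa y,b\kappa^{-1}x)$ on $\F^2\perp\F^2$, where $\det\kappa=-b$. So $g$ permutes $n$ mutually orthogonal planes freely, as required.

Next, there is a $\Delta_v$-equivariant map $X_v\to\Omega$ all of whose fibers have $n/\#\Omega$ elements; here $\Delta_v$ acts on $\Omega$ through the $i$th factor of $\Pi$. If $v=v_0$, this holds because $X_v=\Delta_v$ and the action on $\Omega$ is transitive. Otherwise it holds because $X_v$ is isomorphic to a disjoint union of copies of the free $\Delta_v$-set $\Delta_v\times\Omega$. Let $V^i_\omega$ be the sum of the planes $P_x$ with $x$ above $\omega$. An orthogonal sum of an even number of isometric quadratic planes is split, so $(V^i_\omega)$ is a frame with the stated property. Grouping the planes attached to $v_0$ in any way into $\#\Omega$ equal sets shows that frames exist even if $r=0$.
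\end{proof}

Fix a frame $(V_\omega)$. By the first and third remarks, $U$ acts transitively on frames. For $i\leq r$ choose $u_i\in U$ with $u_iV^i_\omega=V_\omega$ for all $\omega$. For $j\leq s$ choose $u_{r+j}\in U$ with $u_{r+j}g_{r+j}V_\omega=V_{y_j\omega}$ for all $\omega$. Put $\bg'=(u_ig_i)$. The set of $\gamma\in\Pi$ satisfying
$$\iota_{\bg'}(\gamma)V_\omega=V_{\gamma\omega}\qquad\text{for all }\omega\in\Omega$$
is a closed subgroup containing every factor of $\Pi$, so it is all of $\Pi$. In particular $\ker\iota_{\bg'}$ acts trivially on $\Omega$, and hence lies in $\Pi'$. Thus $\bg'\in O(\Pi')$, and Theorem~\ref{maintheorem} is proved. \qed

\section{Grunwald problems inside $K_S$}\label{Grunwald}

We first translate Theorem~\ref{maintheorem} into a statement about number fields.

\begin{proof}[Proof of Corollary~\ref{maincor}]
We may assume that $K'/K$ is Galois. Let $H'=\Gal(K'\cap K_S/K)$. Take $s=\#H\cdot\#H'$, and index the generators of $\widehat{F}_s$ by the pairs $(h,h')\in H\times H'$. By Theorem~\ref{maintheorem} there is a $\bg$ for which $\iota_\bg$ is injective and $\iota_\bg(y_{h,h'})$ has image $h'$ in $H'$. Identify $\Pi$ with its image in $\Gamma_S$.

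Define $\phi\colon\Pi\to H$ to be $\phi_i$ on the $i$th factor and to send $y_{h,h'}$ to $h$. Define also $\phi'\colon\Pi\to(\Z/2\Z)^r$ so that it kills $\widehat{F}_s$ and maps the $i$th factor onto the $i$th copy of $\Z/2\Z$. Both maps are trivial on $\Pi\cap U$ for some open normal subgroup $U\subset\Gamma_S$, so they extend to the open subgroup $\Pi U$. Let $L$ be the fixed field of $\Pi U$, and let $L'$ be the fixed field of the kernel of the extension of $\phi$. Then $\Gal(L'/L)\cong H$. The elements $y_{1,h'}$ fix $L'$, so $L'\cap K'=K$. The $i$th factor of $\Pi$ is a decomposition group of $\Gamma_S$ which fixes $L$. It therefore determines a place $w_i$ of $L$ with $L_{w_i}=K_{v_i}$, at which the decomposition map is $\phi_i$. The $w_i$ are distinct, because their decomposition groups have different images under $\phi'$.
\end{proof}

The hypothesis that $K$ be totally real can be dropped, at the price of letting all the places above a given rational prime ramify.

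\begin{Theorem}
Let $K$ be any number field, and let $\Sigma$ be a finite set of at least two rational primes, with $\ell\in\Sigma$. Let $S$ be a finite set of places of $K$ containing the infinite places and those above $\Sigma$. Then Theorem~\ref{maintheorem} and Corollary~\ref{maincor} hold for $K_S/K$, provided that each $v_i$ lies above $\Sigma\setminus\{\ell\}$ or, if $\ell$ is odd, is real.
\end{Theorem}

\begin{proof}
Let $\Gamma_{\Q,\Sigma}$ be the Galois group of the maximal extension of $\Q$ unramified outside $\Sigma\cup\{\infty\}$, and let $\Pi_\Q$ be the free product attached to the integer $s$ and the places of $\Q$ below the $v_i$. Each $\Gamma_{v_i}$ is a closed subgroup of the corresponding factor of $\Pi_\Q$, and so $\Pi\to\Pi_\Q$ is injective (\cite{RZ}, \S9.1). Hence $\iota_\bg$ is injective whenever the image of $\bg$ in $\Gamma_{\Q,\Sigma}^{r+s}$ lies in the dense set provided by Theorem~\ref{maintheorem} over $\Q$. The restriction map $\Gamma_S\to\Gamma_{\Q,\Sigma}$ is open, so such $\bg$ are dense. That the injective $\iota_\bg$ form a countable intersection of open sets was shown at the start of Section~\ref{proofmain}. Neither that argument nor the proof of Corollary~\ref{maincor} uses any hypothesis on $K$.
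\end{proof}

\end{document}
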